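\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\bb}{\mathfrak b}\newcommand{\ii}{\mathfrak i}
\newcommand{\lv}{\mathfrak l}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Diff}{Diff}
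\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Simple weight modules over Lie algebras and superalgebras of Cartan type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be one of the Lie algebras of polynomial vector fields $W_n$, $\bar S_n$, $\bar H_{2n}$, $K_{2n+1}$, or one of the graded Lie superalgebras of vector fields in Kac's list, including the five exceptional ones, extended by its grading derivation. We classify the simple weight $\g$-modules with finite weight multiplicities. Those of dimension greater than one are in bijection with the pairs $(P,V)$ that satisfy an explicit condition, where $P$ is a simple weight module over a Weyl algebra and $V$ is a simple weight module over the finite-dimensional algebra $\g_0$. The module attached to $(P,V)$ is the unique simple quotient of the tensor module $P\otimes V$. The proof is the same in all types.
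\end{abstract}

\section{Introduction}

The first problem about a category of weight modules is to find its simple objects. For modules with finite weight multiplicities over a reductive Lie algebra it was solved by Fernando \cite{F} and Mathieu \cite{M3}. Weyl algebras enter the answer through the cuspidal modules. Grantcharov and Serganova \cite{GS1} showed that this connection is very tight: using twisted localization, they identified the blocks of bounded $\mathfrak{sp}(2n)$-modules, $n>1$, with blocks of weight modules over a Weyl algebra.

The same problem arises for the infinite-dimensional simple graded Lie algebras of finite growth. By \cite{M2} these are the loop algebras, the Witt algebra, and the four series $W$, $S$, $H$, $K$ of Cartan type. The Witt algebra and $W_1$ were treated in \cite{M1}, and the affine algebras in \cite{DG}. For the Cartan series the study began with Penkov and Serganova \cite{PS}, who described the supports of simple weight modules over $W_n$ and over the algebra $\bar S_n$ of fields with constant divergence. Xue and L\"u \cite{XL} classified the simple bounded $W_n$-modules. Grantcharov and Serganova \cite{GS2} then classified all simple weight $W_n$-modules with finite multiplicities, and the superalgebras $W(m|n)$ were treated in \cite{CLX}. Related questions for $\bar S_2$ are studied in \cite{ZZL}. To our knowledge there has been no classification for the series $S$, $H$ and $K$ in general, nor for the exceptional superalgebras.

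Here we solve the problem for all these algebras at once. Let $\g=\bigoplus\g_i$ be one of $W_n$, $\bar S_n$, $\bar H_{2n}$, $K_{2n+1}$, or one of the superalgebras in Example \ref{super}, and let $\g'$ be its simple ideal. For a module $P$ over the Weyl algebra of the superspace on which $\g$ acts and a $\g_0$-module $V$, the space $T(P,V)=P\otimes V$ is a $\g$-module. Suppose that $P$ and $V$ are simple weight modules and that $\g'\cap\g_0$ acts nontrivially on $V$. Our main result, Theorem \ref{main}, says that $T(P,V)$ has a unique simple quotient $L(P,V)$, and that
\[
(P,V)\longmapsto L(P,V)
\]
\emph{is a bijection from the pairs for which $T(P,V)$ has finite weight multiplicities onto the simple weight $\g$-modules with finite multiplicities and dimension greater than one.}

The modules $P$ are listed in \cite{GS1}, and Lemma \ref{cones} makes the finiteness condition explicit. If $\g_0$ is a Lie algebra, the modules $V$ are given by \cite{F,M3}. This covers the four Cartan series and $E(1|6)$, $E(3|6)$, $E(3|8)$, $E(5|10)$. In the other cases the problem is reduced to the finite-dimensional superalgebra $\g_0$, for which we refer to \cite{DMP}. In Section \ref{explicit} we show that for the four series $L(P,V)=T(P,V)$ unless $V$ is finite-dimensional with zero or fundamental highest weight. We also determine the simple bounded modules.

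The proof for $W_n$ in \cite{GS2} reduces the problem to bounded modules over Levi subalgebras, which are then classified. We avoid this step. In Section \ref{loc} we use twisted localization to replace a simple module by a subquotient of a tensor module with the same annihilator. The only classification used there is the one for $W_1$. In Section \ref{weyl} we attach to the original module a simple bimodule over $\g$ and the Weyl algebra, and this bimodule turns out to be a complete invariant. We never need to know which tensor modules are reducible.

Several ideas are taken from earlier work. Twisted localization is due to Mathieu \cite{M3}, and the division of roots into finite and infinite ones comes from \cite{F,PS}. Tensor modules go back to Rudakov \cite{R1,R2} and Shen \cite{Sh}. Our bimodule is a variant of the $A$-cover of Billig and Futorny \cite{BF}, and identity \eqref{differentiator} is a form of their differentiator identity. Lemma \ref{untwist}(i) extends an isomorphism from \cite{XL}. The use of differential operators with values in $\g$ is suggested by the theory of Lie pseudoalgebras \cite{BDK}.

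As in \cite{PS}, we always include the grading element in the Cartan subalgebra. We do not treat weight modules over $S_n$ and $H_{2n}$ for the smaller torus, nor the two series in Kac's list that are not graded.

\section{Lie superalgebras of vector fields and tensor modules}

We work over $\C$. Modules over superalgebras are $\Z_2$-graded and are considered up to a change of parity. Formulas are written for even elements and extend by the sign rule. The Lie algebra $W_1$ has the basis $e_k=x^{k+1}\partial_x$, $k\ge-1$.

Let $\g=\bigoplus_{i\ge -d}\g_i$ be a graded Lie superalgebra with finite-dimensional components. Let $\h\subset\g_0$ be an even abelian subalgebra that acts diagonally on $\g$ and contains an element $E$ acting on $\g_i$ by $i$. Put $\m=\g_{<0}$. Let $N$ be the unipotent supergroup with Lie superalgebra $\m$, and $N_{\bar0}$ its even part. We assume the following.

\begin{itemize}
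\item[(G1)] $\g=\g'+\h$ for a simple ideal $\g'$, and $\m_{\bar0}\ne0$.
\item[(G2)] There is a nonzero homogeneous linear map $\C[N_{\bar0}]\to\g'$ intertwining the left translation action of $\m_{\bar0}$ with the adjoint action.
\item[(G3)] The space $\m_{\bar0}$ has a basis of root vectors with the following property. For each basis vector $X\in\g^\alpha$ there is an embedding $W_1\subset\g$ with $e_{-1}=X$, $e_0\in\h$ and $e_k\in\g^{-k\alpha}$, such that $\g$ is a union of small submodules and the bracket of two small submodules lies in a small one.
\end{itemize}
Here an $\h$-stable $W_1$-submodule of $\g$ is \emph{small} if its weights lie in finitely many cosets of $\Z\alpha$ and have bounded multiplicities. We call the basis vectors in (G3) \emph{translations}.

\begin{example}\label{classical}
Let $W_n$ be the Lie algebra of all polynomial vector fields on $\C^n$, and let $\bar S_n$, $n\ge2$, consist of those with constant divergence. Let $\bar H_{2n}$ consist of the fields that multiply the symplectic form by a constant, and $K_{2n+1}$ of the contact fields. We take the standard gradings and the diagonal subalgebras $\h$. Then $\g'$ is $W_n$, $S_n$, $H_{2n}$ and $K_{2n+1}$, respectively.

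For (G2) send $f$ to $f\partial_1$ in type $W$, to $(\partial_2f)\partial_1-(\partial_1f)\partial_2$ in type $S$, and to the field with generating function $f$ in types $H$ and $K$.

For (G3) use the fields $f(x_i)\partial_i$ in type $W$, and $f(x_i)\partial_i-f'(x_i)x_j\partial_j$ with a fixed $j\ne i$ in type $S$. In types $H$ and $K$ use the generating functions $y_if(x_i)$ and $x_if(y_i)$, and in type $K$ also $f(t)$. In suitable homogeneous coordinates $x,z_1,z_2,\dots$ each of these copies of $W_1$ has the form $f(x)\partial_x+f'(x)\sum c_iz_i\partial_{z_i}$, so it commutes with the dilation of the variables $z_i$. This dilation grades any space of polynomial tensor fields by $W_1$-submodules that are finitely generated over $\C[x]$. The resulting increasing filtration of $\g$ consists of small submodules. Since the bracket is a bidifferential operator with polynomial coefficients, it maps two terms of the filtration into a third.
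\end{example}

\begin{example}\label{super}
Kac \cite{K} classified the infinite-dimensional simple linearly compact Lie superalgebras. Apart from two series of filtered deformations, they are the completions of the simple graded superalgebras $\g'$ of types
\begin{gather*}
W(m|n),\ S(m|n),\ H(m|n),\ K(m|n),\ HO(m|m),\ SHO(m|m),\\
KO(m|m+1),\ SKO(m|m+1;\beta),\\
E(1|6),\ E(3|6),\ E(3|8),\ E(4|4),\ E(5|10),
\end{gather*}
with $m\ge1$. Take the principal grading, put $\g=\g'+\C E$, and let $\h$ be the diagonal Cartan subalgebra of $(\g_0)_{\bar0}$.

We use the explicit descriptions in \cite{K,CK}. Each $\g'$ is a subquotient of a space of polynomial tensor fields on $\C^m$, possibly twisted by powers of the volume form, and its bracket is a bidifferential operator. Each contains a graded subalgebra $W_m$, $S_m$, $H_m$ or $K_m$ with negative part $\m_{\bar0}$. If $m>1$, this subalgebra can be chosen to act by Lie derivatives. For $E(3|6)$, $E(3|8)$, $E(4|4)$ and $E(5|10)$, for instance, take $S_m$. So (G2) and (G3) follow as in Example \ref{classical}. If $m=1$, the subalgebra is $W_1$ and $\g$ itself is small.
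\end{example}

A \emph{weight module} is a module $M=\bigoplus_{\mu\in\h^*}M^\mu$ on which $\h$ acts diagonally. It is \emph{finite} if all $M^\mu$ are finite-dimensional, and \emph{bounded} if their dimensions are bounded. We write $\supp M$ for its set of weights and $M^*$ for its restricted dual. A $\g$-module is \emph{trivial} if $\g'$ annihilates it. Simple trivial modules are one-dimensional.

Let $\cO=\C[N]$, and let $\cD$ be the algebra of differential operators on $N$. Choose coordinates $w_j$ on $N$ that are $\h$-weight vectors, and let $w_1,\dots,w_m$ be the even ones. Then $\cD$ is the tensor product of the Weyl algebra in $w_1,\dots,w_m$ and a matrix superalgebra. We use right $\cD$-modules and identify them with left modules by transposition.

By \cite[Section 2]{GS1}, a $\cD$-module generated by a common eigenvector of the $w_j\partial_j$, $j\le m$, has finite length. Its simple subquotients have the form
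\begin{equation}\label{P}
P=P_1\otimes\dots\otimes P_m\otimes\Lambda .
\end{equation}
Here $\Lambda$ is the exterior algebra in the odd coordinates, and $P_j$ is $\C[w_j]$, or $\C[w_j^{\pm1}]/\C[w_j]$, or $w_j^{\lambda}\C[w_j^{\pm1}]$ with $\lambda\notin\Z$. We call these the \emph{simple weight $\cD$-modules}. They satisfy $\End_{\cD}P=\C$.

For $Y\in\m$ let $r_Y$ be the corresponding left-invariant vector field. Fix a homogeneous basis $X_i$ of $\g$, and for $X\in\g$ write
\[
\Ad(n^{-1})X=\sum_i f_i(n)X_i\quad(n\in N),\qquad \xi_X=\sum_{\deg X_i<0}f_i\,r_{X_i}.
\]
The sums are finite. The map $X\mapsto-\xi_X$ is the action of $\g$ on $N$ by vector fields. It is injective on $\g'$, and $\xi_Y$ is right-invariant for $Y\in\m$. In particular, the group $Q$ generated by the roots of $\g$ is generated by the weights $\omega_j$ of the coordinates $w_j$.

A \emph{bimodule} is a space with commuting left $\g$-action and right $\cD$-action. For a $\g$-module $M$, the space $\Hom(\cO,M)$ is a bimodule, with $\g$ acting on values and $\cD$ on arguments. We put $\ev(z)=z(1)$. Every bimodule has a second $\g$-action
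\[
X*z=Xz+z\xi_X ,
\]
and on $\Hom(\cO,M)$ we have $\ev(X*z)=X\ev(z)$.

For a right $\cD$-module $P$ and a $\g$-module $J$, let $P\boxtimes J$ be $P\otimes J$ with the operations
\begin{equation}\label{box}
\begin{gathered}
(p\otimes j)f=pf\otimes j,\qquad (p\otimes j)r_Y=pr_Y\otimes j-p\otimes Yj,\\
X(p\otimes j)=\sum_i pf_i\otimes X_ij .
\end{gathered}
\end{equation}
This is a bimodule, because $r_Y(\Ad(n^{-1})X)=-[Y,\Ad(n^{-1})X]$. The formulas \eqref{box} define an automorphism of $\cD^{op}\otimes U(\g)$, which is inverted by using $\Ad(n)$. So every bimodule carries a new pair of commuting actions of $\cD$ and $\g$, which we call \emph{untwisted}. On $P\boxtimes J$ these are the actions on the two factors. If $P$ is as in \eqref{P}, the sub-bimodules of $P\boxtimes J$ are therefore the $P\boxtimes J'$ with $J'$ a submodule of $J$. Moreover, $\g'(P\boxtimes J)=P\boxtimes\g'J$.

In terms of the untwisted actions, the operator $X*$ equals
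\begin{equation}\label{star}
\xi_X\otimes1+\sum_{\deg X_i\ge0}f_i\otimes X_i .
\end{equation}
Dropping the terms of positive degree gives a homomorphism
\[
\tau\colon U(\g)\to\cB:=\cD^{op}\otimes U(\g_0),\qquad
\tau(X)=\xi_X\otimes1+\sum_{\deg X_i=0}f_i\otimes X_i .
\]
For $X\in\g_0$ we have $\tau(X)=\xi_X\otimes1+1\otimes X$. Put $B=\tau(U(\g))$. For a $\g_0$-module $V$, the \emph{tensor module} $T(P,V)$ is $P\otimes V$ with $\g$ acting through $\tau$.

We extend $V$ to $\g_{\ge0}$ by letting $\g_{>0}$ act by zero, and put $I(V)=U(\g)\otimes_{U(\g_{\ge0})}V$. If $V$ is a simple weight module, then $I(V)$ has a unique maximal submodule $R(V)$. The quotient $J(V)$ determines $V$, which is its component of top degree. It is trivial if and only if $\g'_0:=\g'\cap\g_0$ annihilates $V$.

\begin{lemma}\label{untwist}
{\rm(i)} The algebra $\cR$ generated by $\cO$ and the operators $X*$, $X\in\g$, is the untwisted algebra $\cD^{op}\otimes U(\g_{\ge0})$.

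{\rm(ii)} Let $T=T(P,V)$. The bimodule $\Diff(\cO,T)\subset\Hom(\cO,T)$ of differential operators is isomorphic to $P\boxtimes I(V)$.
\end{lemma}

\begin{proof}
(i) One inclusion follows from \eqref{star}. For $Y\in\m$ we have $Y*=\xi_Y\otimes1$, so $\cR$ contains $\cD^{op}$. For homogeneous $X\in\g_{\ge0}$, the sum in \eqref{star} is $1\otimes X$ plus terms with $\deg X_i<\deg X$. Hence $1\otimes X\in\cR$ by induction on the degree.

(ii) Put $Z=P\boxtimes I(V)$. By \eqref{box} and the PBW theorem, the multiplication map $(P\otimes V)\otimes_{\cO}\cD\to Z$ is bijective. Thus $Z\otimes_{\cD}\cO=P\otimes V$. On this quotient $X$ acts as $X*$, that is, as $\tau(X)$. The required isomorphism sends $z$ to the map $f\mapsto z\otimes f$.
\end{proof}

For $P$ as in \eqref{P}, let $\Gamma_P\subset\R^m$ be the cone defined by $c_j\ge0$ if $P_j=\C[w_j]$, and $c_j\le0$ if $P_j=\C[w_j^{\pm1}]/\C[w_j]$. For a simple finite weight $\g_0$-module $V$, let $\Gamma_V\subset Q\otimes\R$ be the cone spanned by the weights of the even root vectors that act injectively on $V$.

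\begin{lemma}\label{cones}
The module $T(P,V)$ is finite if and only if
\begin{equation}\label{cond}
c\in\Gamma_P\ \text{ and }\ -\textstyle\sum_{j\le m} c_j\omega_j\in\Gamma_V\quad\text{imply}\quad c=0 .
\end{equation}
\end{lemma}

\begin{proof}
An even root vector of $\g_0$ is ad-nilpotent, so it acts on $V$ either injectively or locally nilpotently. Let $\Sigma$ be the semigroup generated by the weights of the injective ones. Then $\supp V+\Sigma\subset\supp V$. Placing the injective root vectors on the left in a PBW basis, we also get $\supp V\subset\Phi+\Sigma$ for a finite set $\Phi$.

The monomial basis of $P_1\otimes\dots\otimes P_m$ is indexed by the lattice points of a translate of $\Gamma_P$. If \eqref{cond} holds, the points that contribute to a given weight of $T(P,V)$ lie in finitely many bounded polyhedra. If \eqref{cond} fails, it fails for some integral $c$ with $-\sum c_j\omega_j\in\Sigma$. Then all multiples of $c$ contribute to one weight.
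\end{proof}

\section{Weight modules over $W_1$}

In this section weights are eigenvalues of $e_0$, and every module has its support in a single coset of $\Z$. Let $F(\lambda,b)$ be the module of densities with basis $z_u=x^{u-b}(dx)^b$, $u\in\lambda+\Z$. The action is
\begin{equation}\label{dens}
e_kz_u=(u+bk)z_{u+k}.
\end{equation}
We use the following result of Mathieu \cite{M1}, which is also the case $n=1$ of \cite{GS2}.

\begin{theorem}\label{w1}
Every simple finite weight $W_1$-module is a subquotient of some $F(\lambda,b)$.
\end{theorem}

The support of such a module either equals $\{0\}$ or contains a half-line of the coset. Hence a bounded $W_1$-module has finite length.

\begin{lemma}\label{sl2}
If $e_{-1}$ acts locally nilpotently on a finite weight $W_1$-module, then $\re u$ is bounded below on its support.
\end{lemma}

\begin{proof}
Otherwise there are nonzero vectors $v$ killed by $e_{-1}$ whose weights $c$ have arbitrarily negative real part. We have $e_1^jv\ne0$ for $0\le j\le-2\re c$. The Casimir element of $\langle e_{-1},e_0,e_1\rangle$ acts on these vectors by $c(c-1)$. So it has infinitely many eigenvalues on one weight space, which is impossible.
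\end{proof}

\begin{lemma}\label{rigid}
Let $F$ and $M$ be bounded $W_1$-modules, and let $c\ne0$. Suppose that linear maps $\varphi\colon F^u\to M^{u+c}$ are given for $\re u\gg0$ and commute with all $e_k$, $k\ge1$. Then $\varphi(F^u)=0$ for $\re u\gg0$.
\end{lemma}

\begin{proof}
Suppose the lemma holds for a submodule $F'\subset F$. Then $\varphi$ factors through $F/F'$ in large weights. Similarly, if it holds for $M/M'$, then $\varphi$ takes values in $M'$ in large weights. By induction on the lengths we may assume that $F$ and $M$ are simple.

Suppose that $\varphi(F^u)\ne0$ for infinitely many $u$. By Theorem \ref{w1}, in large weights $F$ and $M$ are given by \eqref{dens}, with parameters $a$ and $b$, say. Writing $\varphi(z_u)=c_uz_{u+c}$, we get $(u+ak)c_{u+k}=(u+c+bk)c_u$ for $k\ge1$. Compare one step of length $k+l$ with two steps of lengths $k$ and $l$. Whenever $c_u\ne0$ and $k,l\ge1$, this gives
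\begin{multline*}
(u+c+b(k+l))(u+ak)(u+k+al)\\
=(u+c+bk)(u+k+c+bl)(u+a(k+l)).
\end{multline*}
These triples $(u,k,l)$ are Zariski dense, so the equality is a polynomial identity. Setting $k=l=0$ gives $(u+c)u^2=(u+c)^2u$. Thus $c=0$, a contradiction.
\end{proof}

\section{Twisted localization of finite weight modules}\label{loc}

Throughout this section $M$ is a nontrivial simple finite weight $\g$-module. Call $\beta\in Q$ \emph{finite} for $M$ if every ray $\mu+\Z_{\ge0}\beta$ meets $\supp M$ in a finite set. Call it \emph{infinite} if $\dim M^{\mu+\beta}\ge\dim M^\mu$ for all $\mu$.

For a translation $X\in\g^\alpha$, the spaces $\bigoplus_kM^{\mu+k\alpha}$ are modules over the copy of $W_1$ in (G3). We call them \emph{strings}. Note that $\alpha(e_0)=-1$.

\begin{lemma}\label{shadow}
Let $X\in\g^\alpha$ be a translation that is not bijective on $M$. Then one of $\pm\alpha$ is infinite and the other is finite.
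\end{lemma}

\begin{proof}
Since $X$ is ad-nilpotent, it acts on $M$ either injectively or locally nilpotently. In the first case $\alpha$ is infinite, and in the second it is finite by Lemma \ref{sl2}. The same argument for $M^*$ shows that $-\alpha$ is infinite if $X$ is surjective, and finite otherwise.

It remains to exclude the case where both $\pm\alpha$ are finite. Then all strings are finite-dimensional, so $W_1$ annihilates $M$. As $\g'$ is simple, $M$ is trivial.
\end{proof}

\begin{proposition}\label{nobij}
If no translation is bijective on $M$, then $M$ is a subquotient of a tensor module.
\end{proposition}

\begin{proof}
For each weight $\alpha$ of $\m_{\bar0}$, let $\sigma_\alpha\in\{\pm\alpha\}$ be the infinite one. For every $\nu\in\h^*$,
\begin{equation}\label{fin}
\{(n_\alpha)\ :\ n_\alpha\in\Z_{\ge0},\ \ \nu-\textstyle\sum n_\alpha\sigma_\alpha\in\supp M\}\quad\text{is finite.}
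\end{equation}
Indeed, for such a tuple we have $\nu-n_\alpha\sigma_\alpha\in\supp M$ for each $\alpha$, and $-\sigma_\alpha$ is finite.

Let $\Gamma\subset Q\otimes\R$ be the cone spanned by the $\sigma_\alpha$ and by the weights of the even root vectors of $\g_0$ that are injective on $M$. All these generators are infinite. The subspace $\Gamma\cap-\Gamma$ is spanned by the generators it contains, and weight multiplicities are constant along each of them. So it contains no $\sigma_\alpha$, and $E$ vanishes on it.

Choose a generic linear functional $\gamma$ in the relative interior of the cone $\{\gamma:\gamma(\Gamma)\le0\}$. Then $\gamma(\sigma_\alpha)<0$ for all $\alpha$, and every element of $Q\cap\ker\gamma$ has degree zero. After choosing a base point, we regard $\gamma$ as a function on the coset of $Q$ containing $\supp M$. We claim that $\gamma$ attains a maximum on $\supp M$.

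Let $\bb$ be the sum of the root spaces of $\m_{\bar0}$ with $\sigma_\alpha=\alpha$. It is a subalgebra, since a sum of infinite roots is infinite. Let $\p$ be the largest $\ad\bb$-stable subspace of $\bb+\g_{\ge0}$. Then $\p=\bb\oplus\ii$, where $\ii=\p\cap\g_{\ge0}$ contains $\h$. The space $[\p,\p]$ is $\ad\bb$-stable and lies in $\bb+\g_{\ge0}$, so $\p$ is a subalgebra.

Choose root vectors $y_1,y_2,\dots$ forming a basis of $\g/\p$. There is an embedding
\[
\g/\p\hookrightarrow\Hom\bigl(U(\bb),\g/(\bb+\g_{\ge0})\bigr).
\]
Hence the weight of $y_i$ has the form $\beta-\sum n_\alpha\sigma_\alpha$, where $\beta$ is a weight of $\m/\bb$. If $y_i$ is even, then $\beta=-\sigma_\beta$. From this and \eqref{fin} we obtain the following.
\begin{itemize}
\item[(a)] A weight vector $v\in M$ is killed by all but finitely many $y_i$.
\item[(b)] Every even $y_i$ acts locally nilpotently on $M$, and $\gamma$ is positive on its weight.
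\item[(c)] For each $c\in\R$, only finitely many $y_i$ have a weight on which $\gamma\le c$.
\end{itemize}

Fix $v\neq0$, and order the $y_i$ so that those that do not kill $v$ come first. By (a) and (b), the ordered monomials in the $y_i$ applied to $v$ span a finite-dimensional space. So $M$ is finitely generated over $\p$ and has a simple $\p$-quotient $M_1$. For every nonzero weight vector $v'\in M$, some ordered monomial in the $y_i$ sends $v'$ to a vector with nonzero image in $M_1$. Therefore
\begin{equation}\label{supp}
\supp M\subset\supp M_1-\{\text{weights of ordered monomials in the }y_i\}.
\end{equation}

By \eqref{fin}, $\bb$ acts locally finitely on the simple $\p$-module $M_1^*$. So $M_1^*$ is finitely generated over $\ii$ and has a simple $\ii$-quotient. Dually, $M_1$ has a simple $\ii$-submodule $M_2$, and $M_1=U(\bb)M_2$. Since $\ii$ is nonnegatively graded and contains $E$, the module $M_2$ is concentrated in one degree. Thus it is a simple module over the finite-dimensional algebra $\ii_0=\ii\cap\g_0$.

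The even root vectors of $\ii_0$ on whose weights $\gamma>0$ are not injective on $M$, so they act locally nilpotently. By the PBW theorem, $\gamma$ takes only finitely many values above any given bound on $\supp M_2$. The same holds on $\supp M_1$, because $\gamma<0$ on the weights of $\bb$. It holds on $\supp M$ by \eqref{supp}, (b) and (c), since an odd $y_i$ occurs at most once in an ordered monomial. This proves the claim.

Write $\g=\g^-\oplus\lv\oplus\g^+$ according to the sign of $\gamma$. Then $\lv\subset\g_0$. Let $S$ be the sum of the weight spaces of $M$ on which $\gamma$ is maximal. Then $M$ is the unique simple quotient of $U(\g)\otimes_{U(\lv+\g^+)}S$.

Take $P$ as in \eqref{P}, with $P_j=\C[w_j]$ if $\gamma(\omega_j)<0$ and $P_j=\C[w_j^{\pm1}]/\C[w_j]$ if $\gamma(\omega_j)>0$. As $\gamma$ is nonzero on the weights of all coordinates, it attains its maximum on a single line in $P$. The operators $\xi_X$, $X\in\lv$, act on this line by a character $\chi$. Let $V$ be the $\g_0$-module induced from the $(\lv+\g^+)\cap\g_0$-module $S\otimes\C_{-\chi}$. The top component of $T(P,V)$ with respect to $\gamma$ is isomorphic to $S$ and is killed by $\g^+$. So $M$ is a subquotient of $T(P,V)$.
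\end{proof}

Let $\Per M$ be the group of all $\beta\in Q$ such that $\dim M^{\mu+\beta}=\dim M^\mu$ for every $\mu$.

\begin{proposition}\label{bij}
Suppose that a translation $X\in\g^\alpha$ is bijective on $M$. Then there is a nontrivial simple finite weight module $M'$ with $\Ann M'=\Ann M$ and $\rk\Per M'<\rk\Per M$.
\end{proposition}

\begin{proof}
The module $M$ is simple over the Ore localization $U_X=U(\g)[X^{-1}]$. Following \cite{M3}, for $s\in\C$ define an automorphism of $U_X$ by
\[
\Theta_s(a)=\sum_{i\ge0}\binom si(\ad X)^i(a)X^{-i}.
\]
It is polynomial in $s$, and for $s\in\Z$ it is conjugation by $X^s$. Hence it preserves every two-sided ideal. Let $M_s$ be the twist of $M$ by $\Theta_s$. It has the same annihilator as $M$, and the same multiplicities up to a shift of weights. The strings of $M$ and $M_s$ are bounded, so they have finite length.

Choose a simple $W_1$-submodule in a string of $M$, and a nonzero vector $v$ in it of $e_0$-weight $u_0$. This submodule is a subquotient of some $F(\lambda,b)$. By \eqref{dens}, the element $e_{-1}^je_j$ acts on its $u$-weight space by
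\[
q_j(u)=(u+bj)(u+1-b)\cdots(u+j-b).
\]
Thus $\Theta_s(e_{-1}^je_j)v=q_j(u_0+s)v$ for all negative integers $s$, and hence for all $s$. Fix $s=b-1-u_0$. As $e_{-1}$ is injective, in $M_s$ we have $e_jv=0$ for all $j\ge1$.

Let $c$ be the $e_0$-weight of $v$ in $M_s$. If $c=0$, then $e_{-1}v$ is also killed by all $e_j$, $j\ge1$, and we replace $v$ by it. So we may assume that $c\ne0$.

Call a vector of $M_s$ \emph{smooth} if, for each small submodule $F\subset\g$, it is killed by $F\cap\g_{\ge i}$ for $i\gg0$. By (G3) the smooth vectors form a $\g$-submodule. The map $Y\mapsto Yv$ from $F$ to $M_s$ commutes with all $e_k$, $k\ge1$, and shifts $e_0$-weights by $c$. Applying Lemma \ref{rigid} to the finitely many strings of $F$, we see that $v$ is smooth.

Every nonzero $\g$-submodule of $M_s$ generates $M_s$ over $U_X$, so it meets the string of $v$ nontrivially. Among the nonzero submodules consisting of smooth vectors, choose one whose intersection with this string is minimal. Let $M'$ be the submodule generated by that intersection. Then $M'$ is simple, and it is nontrivial because $X$ is injective on it. Since $M_s=\bigcup_kX^{-k}M'$, we have $\Ann M'=\Ann M_s=\Ann M$. We also have
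\[
\dim M_s^\mu=\dim (M')^{\mu+k\alpha}\qquad(k\gg0),
\]
and so $\Per M'\subset\Per M$.

Each vector of $M'$ is killed by $e_k$ for $k\gg0$. By \eqref{dens}, the $e_0$-weights of each simple subquotient of a string of $M'$ are then bounded above. So $-\alpha$ is finite for $M'$, and $\Per M'\cap\Z\alpha=0$. As $\alpha\in\Per M$, the rank drops.
\end{proof}

\begin{theorem}\label{ann}
Every nontrivial simple finite weight $\g$-module is annihilated by $\ker\tau$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{bij} until no translation is bijective. Then use Proposition \ref{nobij}.
\end{proof}

\section{From weight $\g$-modules to modules over the Weyl algebra}\label{weyl}

Let $\cB_1\subset\cB$ be the span of $\cO\otimes\g_0$ and of the operators of order at most one in $\cD^{op}$. It is a finitely generated $\cO$-module. It contains $\tau(\g)$ and is stable under $\ad\tau(\g)$. Let $\Pi_k$ be the space of linear maps $\pi\colon\cO\to\g'$ such that
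\begin{equation}\label{order}
\tau(\pi(f))=\sum_{|a|\le k}(\partial^af)\,b_a\qquad\text{for some }b_a\in\cB_1 .
\end{equation}
Put $\Pi=\bigcup_k\Pi_k$.

\begin{lemma}\label{Pi}
The space $\Pi$ is a sub-bimodule of $\Hom(\cO,\g')$. Each $\Pi_k$ is an $\cR$-submodule, generated over $\cO$ by finitely many weight vectors for the action $*$. For large $k$ we have $\ev\Pi_k=\g'$.
\end{lemma}

\begin{proof}
Clearly $\Pi$ is stable under $\cD$, and $\Pi_k$ under $\cO$. We have $[\tau(X),f]=-\xi_X(f)$ for $f\in\cO$. Hence
\[
\tau((X*\pi)(f))=\sum_a([\partial^a,\xi_X]f)\,b_a+\sum_a(\partial^af)[\tau(X),b_a],
\]
which has the form \eqref{order}. So $\Pi_k$ is stable under $*$, and $\Pi$ is a sub-bimodule. Since $\tau$ is injective on $\g'$, the space $\Pi_k$ embeds into the space of differential operators $\cO\to\cB_1$ of order at most $k$. The latter is a finitely generated $\cO$-module spanned by weight vectors, and $\cO$ is Noetherian.

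The subspace $\ev\Pi_k$ is an ideal of $\g'$ containing all values $\pi(f)$, $\pi\in\Pi_k$. So it remains to show that $\Pi\ne0$. Let $\pi$ be the restriction $\cO\to\C[N_{\bar0}]$ followed by the map in (G2). The coefficients of $\Ad(n^{-1})\pi(f)$ are the values of homogeneous maps $\C[N_{\bar0}]\to\cO$ that commute with left translations by $N_{\bar0}$. Write $\cO=\C[N_{\bar0}]\otimes\Lambda$. The components of such a map are invariant differential operators on $N_{\bar0}$, because the graded dual of $\C[N_{\bar0}]$ is $U(\m_{\bar0})$. The odd variables are nilpotent, so the coefficients depend on $f\in\cO$ through differential operators. Thus $\pi\in\Pi$.
\end{proof}

Let $M$ be a $\g$-module. For $\pi\in\Pi$ and $v\in M$, write $\pi\cdot v$ for the map $f\mapsto\pi(f)v$. These maps span a sub-bimodule
\[
\cC(M)\subset\Hom(\cO,M),\qquad\text{with }\ \ev\cC(M)=\g'M .
\]
The functor $\cC$ preserves injections, surjections and sums of submodules.

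Let $\cI\subset\cO\otimes\cO$ be the ideal of the diagonal. Call $z\in\Hom(\cO,M)$ \emph{local} if, for each $\pi\in\Pi$, the map $g\otimes f\mapsto\pi(g)z(f)$ vanishes on a power of $\cI$. By \eqref{order}, all elements of $\Diff(\cO,T)$ are local when $T$ is a tensor module.

For $\pi\in\Pi_k$ and $\pi'\in\Pi_l$, the map $g\otimes f\mapsto\tau(\pi(g))\tau(\pi'(f))$ is a bidifferential operator of total order at most $k+l+1$. So it vanishes on $\cI^{k+l+2}$. Therefore all elements of $\cC(M)$ are local when $M$ is a $B$-module. In particular, let $w$ be an even coordinate and put $q=k+l+2$. Then on every $B$-module
\begin{equation}\label{differentiator}
\sum_{j=0}^{q}(-1)^j\binom qj\,\pi(w^{q-j}f)\,\pi'(w^j)=0\qquad(f\in\cO).
\end{equation}

\begin{lemma}\label{swap}
Let $Z\subset\Hom(\cO,M)$ be a sub-bimodule consisting of local maps. Then $\g'Z=\cC(\ev Z)$.
\end{lemma}

\begin{proof}
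Fix $\pi\in\Pi$ and $z\in Z$, and work modulo a power of $\cI$ on which $g\otimes f\mapsto\pi(g)z(f)$ vanishes. By Taylor's formula there are finitely many $g_j\in\cO$ and $d_j\in\cD$ such that $f\otimes1\equiv\sum_j g_j\otimes d_j(f)$ for all $f$. Hence
\[
\pi(f)z(1)=\sum_j\pi(g_j)\,z(d_jf),
\]
which says that $\pi\cdot\ev(z)\in\g'Z$.

Symmetrically, $g\otimes f\equiv\sum_j g\,d_j(f)\otimes g_j$. This gives
\[
\pi(g)z(f)=\sum_j\pi(g\,d_jf)\,z(g_j),
\]
so $\pi(g)z\in\cC(\ev Z)$. The elements $\pi(g)$ span $\g'$.
\end{proof}

\begin{corollary}\label{simple}
If $M$ is a nontrivial simple $B$-module, then $\cC(M)$ is a simple bimodule and $\g'\cC(M)=\cC(M)$.
\end{corollary}

\begin{proof}
Let $Z\subset\cC(M)$ be a nonzero sub-bimodule. Since $z(f)=\ev(zf)$, the submodule $\ev Z$ is nonzero and so equals $M$. Thus $Z\supset\g'Z=\cC(M)$.
\end{proof}

\begin{proposition}\label{quot}
Let $P$ be a simple weight $\cD$-module, and let $V$ be a simple weight $\g_0$-module with $\g'_0V\ne0$. Then $T(P,V)$ has a unique simple quotient $L(P,V)$. This quotient is nontrivial, and
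\[
\cC(L(P,V))\cong P\boxtimes J(V).
\]
\end{proposition}

\begin{proof}
Put $T=T(P,V)$. Since $J(V)$ is nontrivial, $\g'I(V)$ is not contained in $R(V)$, so it equals $I(V)$. Apply Lemma \ref{swap} to $Z=\Diff(\cO,T)$ and use Lemma \ref{untwist}(ii). We obtain
\[
\cC(T)=\g'Z=Z\cong P\boxtimes I(V).
\]
In particular, $\g'T=\ev Z=T$.

If $T'\subset T$ is a proper submodule, then $\ev\cC(T')\subset T'$. So $\cC(T')$ is a proper sub-bimodule and lies in $P\boxtimes R(V)$. The same inclusion then holds for the sum of all proper submodules, and therefore this sum is proper. The quotient $L(P,V)$ is simple, and it is nontrivial because $\g'T=T$. By Corollary \ref{simple}, $\cC(L(P,V))$ is a simple quotient of $P\boxtimes I(V)$. Hence it is $P\boxtimes J(V)$.
\end{proof}

\begin{theorem}\label{main}
Let $\g$ satisfy {\rm(G1)--(G3)}. Consider the pairs $(P,V)$ that satisfy \eqref{cond}, where $P$ is a simple weight $\cD$-module and $V$ is a simple finite weight $\g_0$-module with $\g'_0V\ne0$. The map $(P,V)\mapsto L(P,V)$ is a bijection from the isomorphism classes of such pairs onto the isomorphism classes of nontrivial simple finite weight $\g$-modules. Moreover, $L(P,V)$ is bounded if and only if $T(P,V)$ is bounded.
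\end{theorem}

\begin{proof}
By Lemma \ref{cones} and Proposition \ref{quot}, $L(P,V)$ is a nontrivial simple finite weight module. It determines the bimodule $P\boxtimes J(V)$, and hence both $P$ and $V$. So the map is well defined and injective.

Now let $M$ be a nontrivial simple finite weight module. By Theorem \ref{ann} it is a $B$-module. Fix $k$ with $\ev\Pi_k=\g'$, and let $\widehat M\subset\cC(M)$ be the span of $\Pi_k\cdot M$. This is an $\cR$-submodule, and it is a weight module for the action $*$.

The vectors $\pi'(1)v$ with $\pi'\in\Pi_k$ and $v\in M$ span $M$. So \eqref{differentiator} shows that
\[
(\pi w^q)\cdot M\subset\sum_{j<q}(\pi w^j)\cdot M\qquad(\pi\in\Pi_k)
\]
for every even coordinate $w$, where $q=2k+2$. Starting from a finite set of $\cO$-generators of $\Pi_k$, we can thus make all exponents less than $q$. Hence $\widehat M=\sum_i\pi_i\cdot M$ for finitely many weight vectors $\pi_i\in\Pi_k$. If $\beta_i$ are their weights, then
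\begin{equation}\label{mult}
\dim\widehat M^\mu\le\sum_i\dim M^{\mu-\beta_i}.
\end{equation}

Fix $\mu\in\supp M$. Every nonzero $\cR$-submodule of $\widehat M$ is mapped onto $M$ by $\ev$, so it has a nonzero $\mu$-weight space. Choose one for which this weight space has the smallest dimension. Let $T$ be the $\cR$-submodule generated by that weight space. Then $T$ is a simple module over $\cR=\cD^{op}\otimes U(\g_{\ge0})$.

For $h\in\h$ we have $h*=\xi_h\otimes1+1\otimes h$, where $\xi_h$ is a linear combination of the operators $w_j\partial_j$. So the commuting operators $w_j\partial_j\otimes1$ preserve the finite-dimensional space $T^\mu$, and they have a common eigenvector there. It follows that $T$ contains a simple weight $\cD$-module $P$. As $T$ is simple and $\End_\cD P=\C$, we get $T=P\otimes V$ for a simple $\g_{\ge0}$-module $V$.

By \eqref{mult}, $V$ is a finite weight module. Being simple, it is concentrated in one degree, so $\g_{>0}V=0$. By \eqref{star}, $T$ with the action $*$ is $T(P,V)$. Thus $M$ is a quotient of $T(P,V)$, and \eqref{cond} holds by \eqref{mult} and Lemma \ref{cones}.

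The simple bimodule $\cC(M)$ is generated by $P\otimes V$, so it is isomorphic to $P\boxtimes J(V)$. By Corollary \ref{simple}, $J(V)$ is nontrivial, that is, $\g'_0V\ne0$. Hence $M\cong L(P,V)$. The last assertion follows from \eqref{mult}.
\end{proof}

\section{Explicit description for the Lie algebras of Cartan type}\label{explicit}

In this section $\g$ is $W_n$ or $\bar S_n$ with $n\ge2$, or $\bar H_{2n}$ or $K_{2n+1}$ with $n\ge1$. Then $\g_0$ is $\mathfrak{gl}(n)$ in the first two cases, and $\mathfrak{sp}(2n)\oplus\C E$ in the last two.

Call a simple $\g_0$-module \emph{fundamental} if it is finite-dimensional and its highest weight for $[\g_0,\g_0]$ is zero or a fundamental weight. We use the following theorem of Rudakov \cite{R1,R2} and Kostrikin \cite{Ko}; see also \cite{BDK}. \emph{If $Z$ is a finite-dimensional simple $\g_0$-module that is not fundamental, then $I(Z)$ is simple.}

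\begin{proposition}\label{irr}
Let $P$ and $V$ be simple weight modules, and suppose that $V$ is not fundamental. Then $L(P,V)=T(P,V)$.
\end{proposition}

\begin{proof}
In types $W$ and $S$ put $Y_k=x_1^k\partial_2$ and $p=1$. In types $H$ and $K$ let $Y_k$ be the field with generating function $x_1^k$, and put $p=2$. In all cases $\m=\C\partial\oplus\m'$, where $[\partial,Y_k]=kY_{k-1}$ and $\m'$ is an ideal of $\m$ commuting with all $Y_k$. Furthermore, $Y_k\in\m'$ for $k<p$, the element $e=Y_p$ is a long root vector of $\g_0$, and $Y_k\in\g_{>0}$ for $k>p$.

Write the elements of $N$ as $\exp(-s\partial)n'$ with $n'\in\exp\m'$. Then
\[
\tau(Y_k)=\sum_{j\le p}\binom kjs^{k-j}b_j ,
\]
where $b_j=r_{Y_j}\otimes1$ for $j<p$ and $b_p=1\otimes e$. All $b_j$ commute with $s$. Therefore
\[
\sum_{i=0}^{2p}(-1)^i\binom{2p}i\tau(Y_i)\tau(Y_{2p-i})=(-1)^p\binom{2p}p\,1\otimes e^2 ,
\]
and so $1\otimes e^2\in B$.

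Let $Z\subset U(\g_0)$ be the adjoint submodule generated by $e^2$. It is simple, and its highest weight is twice the highest root $\theta$. The subspace $\cO\otimes Z\subset\cB$ is stable under $\ad\tau(\g)$. As a $\g$-module it is the restricted dual of $I(Z^*)$, so it is simple. It meets $B$ nontrivially, and hence $\cO\otimes Z\subset B$. Multiplying by elements of $\tau(\m)$, and then of $\tau(\g_0)$, we find that $B$ contains the two-sided ideal $\cD^{op}\otimes U(\g_0)Z$ of $\cB$.

If $ZV\ne0$, this ideal sends each nonzero vector of the simple $\cB$-module $P\otimes V$ onto the whole module. So $T(P,V)$ is simple.

Suppose that $ZV=0$. The conjugates of $e$ span $[\g_0,\g_0]$, and their squares annihilate $V$. So $V$ is finite-dimensional, and its highest weight $\lambda$ satisfies $\langle\lambda,\theta^\vee\rangle\le1$. In types $A$ and $C$ this means that $V$ is fundamental.
\end{proof}

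Thus a nontrivial simple finite weight module is either a tensor module or the unique simple quotient of a tensor module with fundamental fiber. We can also give the analogue of Fernando's theorem on the existence of bounded modules.

\begin{corollary}
The algebras $\bar H_{2n}$, $n\ge2$, and $K_{2n+1}$, $n\ge1$, have no nontrivial simple bounded modules. For $W_n$ and $\bar S_n$, the nontrivial simple bounded modules are exactly the $L(P,V)$ with $\dim V<\infty$.
\end{corollary}

\begin{proof}
By Theorem \ref{main} we have to decide when $T(P,V)$ is bounded. The exponents of the monomial basis of $P$ contain a translate of an orthant. In the first two cases the weights $\omega_j$ are linearly dependent, so $P$ already has unbounded $\h$-multiplicities.

For $W_n$ and $\bar S_n$ the $\omega_j$ form a basis of $Q$. So $T(P,V)$ is bounded if $\dim V<\infty$. If $\dim V=\infty$, then $\supp V$ contains a ray. Arbitrarily many points of this ray contribute to a single weight of $T(P,V)$, provided that the weight lies deep enough in the orthant.
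\end{proof}

\begin{example}
Let $\g$ be $\bar H_{2n}$ or $K_{2n+1}$. Suppose that all $P_j$ are polynomial rings, or that all of them are of the form $\C[w_j^{\pm1}]/\C[w_j]$. Then \eqref{cond} holds for every $V$, since $E$ vanishes on $\Gamma_V$. In particular, each simple cuspidal $\mathfrak{sp}(2n)$-module from \cite{GS1} gives simple finite weight $\g$-modules.

For a module of a different kind, let $\g=K_{2n+1}$ and
\[
P=t^\lambda\C[t^{\pm1}]\otimes\C[x_1,\dots,x_n]\otimes\bigotimes_i\C[y_i^{\pm1}]/\C[y_i],\qquad\lambda\notin\Z .
\]
Choose a functional $\gamma$ that vanishes on the weight of $t$, is negative on the weights of the $x_i$, and is nonzero on all roots of $\g_0$. Then \eqref{cond} holds for every simple $\g_0$-module $V$ of highest weight with respect to $\gamma$, for example for a component of the Weil representation. The translation $\partial_t$ acts bijectively on $L(P,V)$, so this module has no highest weight for any triangular decomposition of $\g$.
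\end{example}

\begin{thebibliography}{DMP}

\bibitem[BDK]{BDK} B. Bakalov, A. D'Andrea, V. Kac, \emph{Irreducible modules over finite simple Lie pseudoalgebras I, II, III}, Adv. Math. \textbf{204} (2006), \textbf{232} (2013), \textbf{392} (2021).

\bibitem[BF]{BF} Y. Billig, V. Futorny, \emph{Classification of irreducible representations of Lie algebra of vector fields on a torus}, J. Reine Angew. Math. \textbf{720} (2016), 199--216.

\bibitem[CLX]{CLX} Y. Cai, R. L\"u, Y. Xue, \emph{Classification of simple strong Harish-Chandra modules over the Lie superalgebra of vector fields on $\C^{m|n}$}, preprint, 2021.

\bibitem[CK]{CK} S.-J. Cheng, V. Kac, \emph{Structure of some $\Z$-graded Lie superalgebras of vector fields}, Transform. Groups \textbf{4} (1999), 219--272; errata with N. Cantarini, ibid. \textbf{9} (2004), 399--400.

\bibitem[DG]{DG} I. Dimitrov, D. Grantcharov, \emph{Classification of simple weight modules over affine Lie algebras}, arXiv:0910.0688.

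\bibitem[DMP]{DMP} I. Dimitrov, O. Mathieu, I. Penkov, \emph{On the structure of weight modules}, Trans. Amer. Math. Soc. \textbf{352} (2000), 2857--2869.

\bibitem[F]{F} S. Fernando, \emph{Lie algebra modules with finite-dimensional weight spaces I}, Trans. Amer. Math. Soc. \textbf{322} (1990), 757--781.

\bibitem[GS1]{GS1} D. Grantcharov, V. Serganova, \emph{Category of $\mathfrak{sp}(2n)$-modules with bounded weight multiplicities}, Mosc. Math. J. \textbf{6} (2006), 119--134.

\bibitem[GS2]{GS2} D. Grantcharov, V. Serganova, \emph{Simple weight modules with finite weight multiplicities over the Lie algebra of polynomial vector fields}, J. Reine Angew. Math. \textbf{792} (2022), 93--114.

\bibitem[K]{K} V. Kac, \emph{Classification of infinite-dimensional simple linearly compact Lie superalgebras}, Adv. Math. \textbf{139} (1998), 1--55.

\bibitem[Ko]{Ko} I. A. Kostrikin, \emph{Irreducible graded representations of Lie algebras of Cartan type}, Soviet Math. Dokl. \textbf{19} (1978), 1369--1371.

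\bibitem[M1]{M1} O. Mathieu, \emph{Classification of Harish-Chandra modules over the Virasoro Lie algebra}, Invent. Math. \textbf{107} (1992), 225--234.

\bibitem[M2]{M2} O. Mathieu, \emph{Classification of simple graded Lie algebras of finite growth}, Invent. Math. \textbf{108} (1992), 455--519.

\bibitem[M3]{M3} O. Mathieu, \emph{Classification of irreducible weight modules}, Ann. Inst. Fourier \textbf{50} (2000), 537--592.

\bibitem[PS]{PS} I. Penkov, V. Serganova, \emph{Weight representations of the polynomial Cartan type Lie algebras $W_n$ and $\bar S_n$}, Math. Res. Lett. \textbf{6} (1999), 397--416.

\bibitem[R1]{R1} A. N. Rudakov, \emph{Irreducible representations of infinite-dimensional Lie algebras of Cartan type}, Math. USSR Izv. \textbf{8} (1974), 836--866.

\bibitem[R2]{R2} A. N. Rudakov, \emph{Irreducible representations of infinite-dimensional Lie algebras of types $S$ and $H$}, Math. USSR Izv. \textbf{9} (1975), 465--480.

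\bibitem[Sh]{Sh} G. Shen, \emph{Graded modules of graded Lie algebras of Cartan type I. Mixed products of modules}, Sci. Sinica Ser. A \textbf{29} (1986), 570--581.

\bibitem[XL]{XL} Y. Xue, R. L\"u, \emph{Classification of simple bounded weight modules of the Lie algebra of vector fields on $\C^n$}, Israel J. Math. \textbf{253} (2023), 445--468.

\bibitem[ZZL]{ZZL} X. Zheng, Y. Zhao, G. Liu, \emph{The category of Whittaker modules over the Cartan type Lie algebra $\bar S_2$}, arXiv:2604.25185.

\end{thebibliography}

\end{document}
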